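\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ol}{\mathfrak{o}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spf}{Spf}

\newenvironment{pr}{\noindent{\it Proof:}\rm}{\hfill $\Box$\medskip}
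\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title[Supersingular representations that do not lift]{On supersingular representations that do not lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be odd and let $F$ be an extension of $\Q_p$ of finite degree at least $17$. We construct absolutely irreducible admissible supersingular mod $p$ representations of ${\rm GL}_2(F)$ which are not the reduction of any unitary Banach space representation. More generally, every singularity of finite type over $\Z$ with residue characteristic $p$ is a retract of the universal deformation space of such a representation. This follows from a theorem which transfers deformation problems from the diagonal torus to supersingular representations.
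\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, $F$ an extension of $\Q_p$ of finite degree $f$ and $G={\rm PGL}_2(F)$. Let $\ol$ be the ring of integers in another finite extension of $\Q_p$ and $k$ its residue field. To an absolutely irreducible admissible smooth $G$-representation $\pi$ over $k$, T. Schmidt attaches a universal deformation ring $R(G,\ol,\pi)$ whose $\ol$-valued points are the unitary Banach space representations lifting $\pi$ (cf. \cite{Sch}). He leaves the geometry of this ring open. The first question to ask is whether it has a point in characteristic zero at all.

We show that it need not, and that it obeys Murphy's law in the sense of R. Vakil \cite{Vak}. Suppose $f\geq 17$ and let $x$ be a closed point of characteristic $p$ on a scheme of finite type over $\Z$. After enlarging $k$ we find a supersingular $\pi$ such that the completed local ring at $x$, taken over $\ol$, is a retract of $R(G,\ol,\pi)$ (Thm. \ref{murphy}). In particular, for each $a\geq1$ there is a $\pi$ which lifts modulo $p^a$ but to no ring in which $p^a\neq0$. If $F$ contains no primitive $p$-th root of unity and its degree is large in terms of $x$, then the singularity type of $x$ occurs exactly, without retraction (Thm. \ref{exact}). Parabolic induction gives irreducible admissible representations without lifts for all ${\rm GL}_n(F)$, $n\geq2$.

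The earlier results known to us point the other way. For $F=\Q_p$ and $p\geq5$ the deformation ring of a supersingular representation is formally smooth, by work of P. Colmez, M. Kisin and V. Pa\v{s}k\=unas (cf. \cite{Pas13}). Deformation rings of parabolically induced representations are reduced to those of Levi subgroups in \cite{HSS}. For unramified $F$ the generic representations arising from Shimura curves have lifts \cite{BHHMS}, and every irreducible admissible $\pi$ \emph{embeds} into a representation which lifts \cite{Pas10}. On the Galois side all local framed deformation rings are flat complete intersections \cite{BIP}. Hence no correspondence compatible with deformations can account for all supersingular representations. Arbitrary deformation rings were known for profinite groups \cite{Dor,EM}, but there the group is built from the ring.

\bigskip

Our main result (Thm. \ref{main}) starts from a suitable admissible representation $V$ of the diagonal torus. It produces an irreducible $\pi$ whose deformation functor is formally smooth over that of $V$. Since $V$ is dual to a module over a power series ring, the theorems of Vakil and of J. Jelisiejew \cite{Jel} then apply. We obtain $\pi$ as a cosyzygy of $\Ind V$, formed with the envelopes of C. Breuil and Pa\v{s}k\=unas \cite{BP}. The difficulty is to make it irreducible. An envelope is glued from a vertex and an edge of the tree of $G$, and we choose the gluing at random. A proper subrepresentation would then have to satisfy more conditions than it has parameters. The inequality behind this (Prop. \ref{ineq}) is a quantitative relative of the theorem of B. Schraen and Z. Wu that supersingular representations are not finitely presented for $F\neq\Q_p$ (cf. \cite{Schr,Wu}).

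The bound $17$ comes from the dimension $16$ in \cite{Jel}; the main result needs only $f\geq3$. We do not decide whether all supersingular representations lift when $2\leq f\leq16$ or $p=2$, and our examples are not explicit.

\bigskip

Section 2 contains the facts on Iwasawa algebras that we need. In section 3 we study deformations of envelopes and state the main result, which is proved in section 4. Section 5 deduces Murphy's law, and section 6 the consequences for Banach space representations.

\section{Iwasawa algebras}

From now on $f\geq2$. Let $\varpi$ be a uniformizer of $F$, let $q$ be the cardinality of its residue field and put $P=q^{1/f}$. We assume $\mathbb{F}_q\subseteq k$. Let $K={\rm PGL}_2(\mathcal{O}_F)$, with principal congruence subgroups $K_l$, upper triangular Iwahori subgroup $I$ and pro-$p$ Iwahori subgroup $I_1$. Put $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$ and $N=I\rtimes\langle\Pi\rangle$, so that $G=K*_IN$. Let $v_0$ be the vertex of the tree fixed by $K$ and $v_\nu={\rm diag}(1,\varpi)^\nu v_0$. Then $\Pi$ exchanges $v_0$ and $v_1$.

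For a compact group $\cG$ we write $\La(\cG)=k[[\cG]]$. Modules are finitely generated and $(.)^\vee$ denotes the Pontryagin dual. We write $\dim_k$ for vector space dimension; the dimension of a module is its Gelfand--Kirillov dimension.

\subsection{Filtrations}\label{filt}

Fix a large integer $m$, put $H=K_m\cap\Pi K_m\Pi^{-1}$ and let $\m$ be the maximal ideal of $\La(H)$. The group $H$ is the product of its upper unipotent, diagonal and lower unipotent parts. Choose $\Z_p$-bases of these adapted to the filtration by the $K_l$. We obtain an ordered basis $g_1,\dots,g_{3f}$ with $f$ \emph{upper}, $f$ \emph{diagonal} and $f$ \emph{lower} indices. Put $b^\al=\prod(g_i-1)^{\al_i}$.

A \emph{weight} is a vector $w\in\mathbb{R}_{>0}^{3f}$ with $\max w_i\leq p^4\min w_i$. We put $w(\al)=\sum w_i\al_i$ and let $F_w^n$, for real $n$, be the closed span of the $b^\al$ with $w(\al)\geq n$. Since $m$ is large, each weight is proportional to one coming from a $p$-valuation with abelian graded Lie algebra. Hence $F_w$ is a ring filtration and $\gr_w\La(H)$ is a polynomial ring (cf. \cite{Laz}, III.2.3). For a module $M$ let $\ord_w$ be the order function of the filtration $F_w^nM$ and $\Ch_w(M)$ the support of $\gr_wM$. Fix $d\geq1$. On modules of dimension $\leq d$ the \emph{multiplicity}
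\[e_w(M)=\lim_n n^{-d}\dim_k M/F_w^nM\]
is additive, and it vanishes exactly in dimension $<d$.

Let $g_i\in K_{l_i}\setminus K_{l_i+1}$. For $\nu=-1,0,1$ let $w_\nu$ be the weight with entries $P^{l_i+\nu}$, $P^{l_i}$, $P^{l_i-\nu}$ at the upper, diagonal and lower indices respectively. We abbreviate $F_\nu,\ord_\nu,e_\nu$. The filtration $F_0$ is the restriction of the $K$-stable filtration $\mathfrak{F}^n$ of $\La(K_m)$ in which $g-1$ has degree $P^l$ for $g\in K_l\setminus K_{l+1}$. The filtration $F_\nu$ is attached to $v_\nu$ in the same way. In particular $\Pi$ exchanges $F_0$ and $F_1$. Multiplicities do not change when $H$ is replaced by an open subgroup with the induced filtration. So $e_\nu$ is defined for modules over any small open subgroup, and $G$ permutes these multiplicities as it permutes the vertices.

We recall the formalism of standard monomials. Choose generators $m_j$ of $M$ and denote the monomial $b^\al m_j$ simply by $\al$. Order the monomials by a weight $w$, breaking ties by further weights and then lexicographically. Those which are not a (possibly infinite) linear combination of larger ones form a topological basis $\cB$ of $M$. The \emph{leading monomial} $\al$ of $y\in M$ is the least one in its expansion, and $\ord_w(y)=w(\al)$. If $\al+\beta\in\cB$, then $b^\beta y$ has leading monomial $\al+\beta$. The set $\cB$ is a finite disjoint union of \emph{cones} $\gamma+\N^\sigma$, where $\sigma$ is a set of at most $d$ indices. For any weight $w'$ we therefore have
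\begin{equation}\label{touch}
e_{w'}(M)\leq\sum_{\text{cones with }|\sigma|=d}\vol_{w'}(\sigma),\qquad \vol_{w'}(\sigma)=\Big(d!\prod_{i\in\sigma}w'_i\Big)^{-1},
\end{equation}
with equality for $w'=w$. The complement of $\cB$ is generated by the leading terms of finitely many relations. Any other order giving these relations the same leading terms yields the same $\cB$. By Dickson's lemma this amounts to finitely many inequalities on the weights.

The ring $\La(H)$ is Auslander regular. Let $M$ be \emph{pure} of dimension $d$, i.e. all its nonzero submodules have dimension $d$. Put $E=\Ext^{3f-d}_{\La(H)}(\,.\,,\La(H))$ and $\tM=E(E(M))$. Then $\tM$ is pure and contains $M$ with quotient of dimension $\leq d-2$. For integral $w$ there is a good filtration on $M$ whose graded module is pure, so that $\Ch_w(M)$ is equidimensional (cf. \cite{Bj} and \cite{LvO}, Ch. III). If $M$ is dual to an admissible $G$-representation, then so is $\tM$, compatibly with $M\subseteq\tM$ (cf. \cite{Ko}). We need a variant of Hartshorne's connectedness theorem, of a kind familiar from microlocal analysis.

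\begin{lem}\label{split}
Let $M$ be pure of dimension $d$ and $w$ integral. Suppose $\Ch_w(M)=C'\cup C''$, where $C',C''$ are unions of irreducible components and $\dim C'\cap C''\leq d-2$. Then $\tM=\tM'\oplus\tM''$ with $\Ch_w(\tM')=C'$ and $\Ch_w(\tM'')=C''$.
\end{lem}
\begin{pr}
Filter $M$ so that $\gr M$ is pure. Let $z_i$ be homogeneous generators of the ideal of $C'$. The algebraic microlocalization $M_{z_i}$ has a separated filtration with graded module $(\gr M)[1/z_i]$ (cf. \cite{LvO}, Ch. IV). Let $M'$ be the kernel of $M\rightarrow\bigoplus M_{z_i}$, so that $\Ch_w(M')\subseteq C'$. Give $M/M'$ the filtration induced from $\bigoplus M_{z_i}$. Comparing in the $M_{z_iz_j}$ shows that its graded module embeds into the sections of $\gr M$ on the complement of $C'$. Every associated variety of $\gr M$ not contained in $C'$ meets $C'$ in codimension $\geq2$. These sections therefore form a finitely generated module (\cite{EGA}, 5.11.1), with support in $C''$. Hence the filtration is good and $\Ch_w(M/M')\subseteq C''$.

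Define $M''$ symmetrically. Then $M'\cap M''$ and $M/(M'+M'')$ have dimension $\leq d-2$. The first vanishes by purity, and $E(M)\rightarrow E(M')\oplus E(M'')$ is bijective.
\end{pr}

\subsection{Two-sided ideals}

The next proof develops ideas of K. Ardakov, F. Wei and J. Zhang: commutators with $p^r$-th powers \cite{AWZ}, and controller subgroups and Moore determinants \cite{Ar}.

\begin{prop}\label{ideals}
Every nonzero two-sided ideal of $\La(H)$ has finite codimension.
\end{prop}
\begin{pr}
Otherwise there are an open subgroup $H'\subseteq H$ and a nonzero prime ideal $\qf\subseteq\La(H')$ of infinite codimension. Choose them so that $B=\La(H')/\qf$ has minimal Goldie rank.

Let $H''$ be open and normal in $H'$ and let $A$ be the image of $\La(H'')$ in $B$. Then $A$ is semiprime and its minimal primes are $H'$-conjugate. Their preimages in $\La(H'')$ are nonzero and of infinite codimension, since $A$ and $B$ have the same dimension. The Goldie rank of a semiprime noetherian ring is the maximal length of a chain of left annihilators, so that of $A$ is at most that of $B$. By minimality $A$ is prime. We deduce:

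\smallskip
$(*)$ \emph{If $\mathfrak{b}\subseteq B$ is a nonzero $A$-subbimodule, then the left module $A$ embeds into a finite power of $\mathfrak{b}$.}
\smallskip

\noindent Indeed, if the left annihilator of $\mathfrak{b}$ in $A$ were nonzero, so would be the intersection of its $H'$-conjugates. This would generate a nonzero ideal of the prime ring $B$ killing $\mathfrak{b}$. So $A$ acts faithfully on a finite set of generators of the right $A$-module $\mathfrak{b}$.

View $\La(H')$ as measures on $H'$. The locally constant functions $\phi$ with $\phi\qf\subseteq\qf$ form an algebra stable under left and right translations. It therefore consists of all locally constant functions on $H'/H^\chi$ for a closed normal subgroup $H^\chi$. As $\mathfrak{sl}_2(F)$ is simple over $\Q_p$, this subgroup is trivial or open. If it were trivial, restricting a nonzero measure in $\qf$ to a suitable compact open set would give a unit in $\qf$. So $H^\chi$ is open.

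Let $L$ be the $\Z_p$-span of the $(1-\Ad h)X$ with $h\in H^\chi$ and $X\in\mathfrak{sl}_2(\mathcal{O}_F)$. It is a lattice. Fix $r_0$ such that $U=\exp(p^{r_0}L)$ is a uniform subgroup of $H^\chi$. Filter the left $\La(U)$-module $B$ by the powers of the maximal ideal $\m_U$, and let $\pf\subseteq\gr\La(U)={\rm Sym}(L\otimes k)$ be a minimal prime of $\gr B$. Choose a basis $Y_i$ of $L$ such that $Y_1,\dots,Y_s$ are $\mathbb{F}_p$-independent modulo $\pf$ and the others lie in $\pf$. Since $B$ is infinite, $s\geq1$. Put $c_i=\exp(p^{r_0}Y_i)-1$.

For $h\in H^\chi$ write $(1-\Ad h)X\equiv\sum\phi_i(h)Y_i$ modulo $pL$, and extend the $\phi_i$ by zero to $H'$. Choose $X$ with $\phi_1\neq0$. As $\phi_1(1)=0$, we have $\phi_1\qf\not\subseteq\qf$. For $r$ large and $g=\exp(p^{r+r_0}X)$ the Campbell--Hausdorff formula gives
\[ghg^{-1}h^{-1}-1\equiv\sum_i\phi_i(h)c_i^{p^r}\pmod{\m_U^{2p^r}}\qquad(h\in H^\chi).\]
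Let $\lambda\in\qf$ and let $y_i\in B$ be the class of $\phi_i\lambda$. The restriction $\lambda'$ of $\lambda$ to $H^\chi$ lies in $\qf$, hence so does $g\lambda'g^{-1}-\lambda'$. Therefore $\sum c_i^{p^r}y_i\in\m_U^{2p^r}B$.

Pass to the microlocalization $B_\pf$. For $i>s$ the symbol $Y_i$ is nilpotent on $\gr B_\pf$, so $\deg(c_i^{p^r}y_i)-p^r$ tends to infinity with $r$. The same then holds for $\sum_{i\leq s}c_i^{p^r}y_i$. Suppose $y_1,\dots,y_s$ are not all zero in $B_\pf$, and let $\bar y_i$ be their classes in the least degree that occurs. Then $\sum_{i\leq s}Y_i^{p^r}\bar y_i=0$ for all large $r$. The determinant of $s$ consecutive equations is a power of a Moore determinant, which is a product of nonzero $\mathbb{F}_p$-linear combinations of $Y_1,\dots,Y_s$. It is invertible at $\pf$, a contradiction.

Thus $\mathfrak{b}=(\phi_1\qf+\qf)/\qf$ lies in the kernel $B_0$ of $B\rightarrow B_\pf$. If $H''$ is so small that $\phi_1$ is $H''$-invariant, then $\mathfrak{b}$ is a nonzero $A$-subbimodule. By $(*)$ the modules $B_0$ and $B$ have the same characteristic variety over $U^{p^r}\subseteq H''$, hence over $U$. But $\pf$ lies on one and not on the other.
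\end{pr}

\subsection{Ranks}

Let $\cG$ be one of $K,I,N$. For a $\La(\cG)$-module $M$ put $\rk_\cG M=[\cG:H]^{-1}\rk_{\La(H)}M$.

\begin{prop}\label{rank}
Given $M$ and $\ep>0$ there is a constant $C$ such that every finite $\La(\cG)$-module $W$ satisfies
\[\dim_k\Hom_\cG(M,W)\leq(\rk_\cG M+\ep)\dim_kW+C\dim_kW/\m W.\]
If $M$ is projective, the reverse inequality holds with $-\ep$ and $-C$.
\end{prop}
\begin{pr}
We first use an argument of J. T. Stafford \cite{Sta}. Let $Y$ be a torsion right $\La(H)$-module of dimension $d\geq1$. We claim that $\dim Y/x\La(H)<d$ for some $x\in Y$, and argue by induction on the multiplicity for the $\m$-adic filtration. We may assume $Y$ pure. Let $Y_1\neq0$ be a submodule of least multiplicity; its proper quotients have dimension $<d$. By induction there is $x$ with $\dim Y/(Y_1+x\La(H))<d$. The annihilator $\mathfrak{c}$ of $x$ is nonzero and $Y_1$ is faithful by Prop. \ref{ideals}, so $y\mathfrak{c}\neq0$ for some $y\in Y_1$. Then $(x+y)\La(H)$ meets $Y_1$ nontrivially, and $x+y$ has the required property.

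Iterating, any torsion module has $3f$ elements generating a submodule of finite codimension. Apply this to $(\La(H)/\lambda\La(H))^l$ for $\lambda\neq0$ and tensor with $W$. We get
\[\dim_k\ker(\lambda|_W)=\dim_kW/\lambda W\leq\frac{3f}{l}\dim_kW+C_l\dim_kW/\m W.\]
This proves the proposition for torsion $M$, because then $\Hom_\cG(M,W)$ embeds into a finite sum of such kernels. The group $\cG$ has no nontrivial finite normal subgroup, so $\La(\cG)$ is prime \cite{AB}. Hence some power of an arbitrary $M$ is an extension of a torsion module by a free one, and the first assertion follows. For the second, apply it to a complement of $M$ in a free module.
\end{pr}

\section{The deformation functor}

\subsection{Lifts}

Representations are smooth and $\Ext$-groups are taken among smooth representations. Let $\rho$ be an admissible representation over $k$, and $A$ an artinian local $\ol$-algebra with residue field $k$. A \emph{lift} of $\rho$ to $A$ is a representation $\rho_A$ on a free $A$-module together with an isomorphism $\rho_A\otimes_Ak\simeq\rho$. Let $D_\rho(A)$ be the set of isomorphism classes of lifts. If $\rho$ has only scalar endomorphisms, then $D_\rho$ is pro-represented by a profinite local $\ol$-algebra $R(G,\ol,\rho)$ (\cite{Sch}, Thm. 3.8; see \cite{HSS} for the passage to duals). A morphism $D\rightarrow D'$ of such functors is \emph{formally smooth} if $D(A)\rightarrow D(A')\times_{D'(A')}D'(A)$ is onto for every surjection $A\rightarrow A'$. It suffices to test surjections whose kernel has length one.

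\subsection{Envelopes}

An \emph{envelope} of an admissible $G$-representation $Z$ is a $G$-representation $\Om\supseteq Z$ such that $\Om|_K$ is an injective hull of $Z|_K$. It is admissible, and it is injective over $I$ and $N$ because $p$ is odd.

Envelopes exist (\cite{BP}, Cor. 9.11). We recall why. Over $I$ the injective hull $\Om$ of $Z|_K$ is the sum of the injective hull of $Z|_N$ and a complement $\Om'$. A character $\chi$ of $I/I_1$ and its $\Pi$-conjugate occur equally often in $Z^{I_1}$. They also do so in $\Om^{I_1}$, since their inductions to $K$ have the same constituents. So the $I$-action on $\Om'^{I_1}$, and with it that on $\Om'$, extends to $N$.

The amalgam $G=K*_IN$ gives exact sequences
\begin{equation}\label{MV}
\Ext_I^{i-1}(Y,Y')\longrightarrow\Ext^i_G(Y,Y')\longrightarrow\Ext^i_K(Y,Y')\oplus\Ext^i_N(Y,Y').
\end{equation}
In particular $\Ext_G^i(\,.\,,\Om)=0$ for $i\geq2$.

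\begin{lem}\label{smooth}
Let $\Om$ be an envelope of $Z$, and let $D$ be the functor of lifts of the exact sequence $0\rightarrow Z\rightarrow\Om\rightarrow Q\rightarrow0$.

(i) The morphism $D\rightarrow D_Z$ is formally smooth.

(ii) If $\Ext^2_G(\Om,Z)=0$, then $D\rightarrow D_Q$ is formally smooth.
\end{lem}
\begin{pr}
Let $A\rightarrow A'$ have kernel $(a)$ of length one, and let $0\rightarrow Z'\rightarrow\Om'\rightarrow Q'\rightarrow0$ be a lift to $A'$. A star denotes the linear dual over $A$ or $A'$.

(i) This is the gluing argument of \cite{Pas10}. Let $Z_A$ lift $Z'$. For $\cG=K,N$ the module $\Om'^*$ is projective over $A'[[\cG]]$, so it lifts to a projective $A[[\cG]]$-module $M_\cG$. The map $M_\cG\rightarrow\Om'^*$ lifts to a surjection onto $Y=\Om'^*\times_{Z'^*}Z_A^*$. By projectivity there is an $I$-map $M_K\rightarrow M_N$ over $Y$, and it is bijective by Nakayama's lemma. It defines an action of $K*_IN$ on $M_K$ for which the map to $Y$ is equivariant. Dualizing gives the required lift.

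(ii) Put $\mathcal{C}=\tau_{\geq-1}(k\otimes^L_A\Om')$. There is a triangle $\Om[1]\rightarrow\mathcal{C}\rightarrow\Om$ in the derived category of $G$-representations over $k$, and $\Hom(\mathcal{C},Y[1])=\Ext^1_{A[G]}(\Om',Y)$. Restriction to $\Om[1]$ sends an extension to the map $\Om\rightarrow Y$ induced by multiplication with $a$. The lifts of $\Om'$ to $A$ are thus the extensions by $Y=\Om$ which restrict to the identity.

Let $Q_A$ lift $Q'$. Then $\Om'\times_{Q'}Q_A$ defines $\gamma:\mathcal{C}\rightarrow Q[1]$, restricting to the projection $\Om\rightarrow Q$. The composite $\mathcal{C}\rightarrow Z[2]$ vanishes on $\Om[1]$, so it comes from $\Ext^2_G(\Om,Z)=0$. Hence $\gamma$ lifts to $\tilde\gamma:\mathcal{C}\rightarrow\Om[1]$, restricting to $1+u$ with $u:\Om\rightarrow Z$. By the same vanishing $u$ extends to a map $\mathcal{C}\rightarrow Z[1]$, which we subtract from $\tilde\gamma$. This gives a lift $\Om_A$ of $\Om'$ with a compatible surjection onto $Q_A$. Its kernel is a lift of $Z'$.
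\end{pr}

\subsection{Ordinary parts}

Let $T\simeq F^\times$ be the diagonal torus, $T_0$ its maximal compact subgroup, $T_l=T\cap K_l$ and $t={\rm diag}(\varpi,1)$. Let $\Ind$ denote induction from the lower triangular Borel subgroup $\bar B=T\bar U$, and let $U_0$ be the upper unipotent subgroup of $K$. We use the following results of M. Emerton on admissible representations (cf. \cite{EmI,EmII}).

The functor $\Ind$ is fully faithful, with right adjoint $\Ord$. The latter extends to a $\delta$-functor $H^i\Ord$, computed from $H^i(U_0,\,.\,)$, and $H^i\Ord(\Ind V)=0$ for $0<i<f$. For $l\geq1$ the space $(\Ord Z)^{T_l}$ is the largest direct summand of $Z^{U_0K_l}$ on which the operator $\sum_{u\in U_0/tU_0t^{-1}}ut$ is bijective.

\begin{lem}\label{ord}
Let $\Om$ be an envelope of $Z$.

(i) $\Ord\Om$ is an injective hull of $\Ord Z$ over $T_0$, and $H^i\Ord\Om=0$ for $i>0$.

(ii) Let $\eta$ be a character of $G$. If $\Ext^i_G(\eta,Z)=0$ for all $i$, then the same holds for $\Om$ and $\Om/Z$.
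\end{lem}
\begin{pr}
(i) The vanishing holds because $\Om$ is injective over $U_0$. The space $\Om^{U_0K_l}$ is injective over $T_0/T_l$, hence so is $(\Ord\Om)^{T_l}$. Thus $\Ord\Om$ is injective over $T_0$. The operator $\sum ut$ maps $\Om^{I_1}$ into the $K$-socle of $\Om$ (\cite{Pas07}, Lem. 4.1), which lies in $Z$. So $(\Ord\Om)^{T_1}=(\Ord Z)^{T_1}$.

(ii) After a twist $\eta=1$. Since $\Ind_I^K1$ is semisimple, $\Om^I=Z^I$. The cohomology of $G$ in $\Om$ is computed by the complex $\Om^K\oplus\Om^N\rightarrow\Om^I$, which therefore equals $Z^K\oplus Z^N\rightarrow Z^I$. This map is bijective because $H^0(G,Z)=H^1(G,Z)=0$.
\end{pr}

\subsection{The main result}

The following theorem will be proved in section \ref{mainproof}.

\begin{theo}\label{main}
Let $f\geq3$ and let $V$ be an admissible $T$-representation over $k$ such that
\begin{itemize}
\item[(a)] the $\La(T_0)$-module $V^\vee$ has dimension $r\geq2$ and projective dimension $f-r$,
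\item[(b)] $t^2-1$ is bijective on $V$,
\item[(c)] there is a $k$-algebra homomorphism $\End_T(V)\rightarrow k$.
\end{itemize}
Then there are an absolutely irreducible admissible supersingular $G$-representation $\pi$ over $k$ and a formally smooth morphism $D_\pi\rightarrow D_V$. The same $\pi$ serves for every $\ol$ and, after extension of scalars, for every finite extension of $k$.
\end{theo}

Remark: The condition $r\geq2$ lets us resolve the ordinary part of $\Ind V$ in fewer than $f$ steps, before $H^f\Ord$ interferes.

\section{Proof of the main result}\label{mainproof}

\subsection{An inequality for two filtrations}

\begin{prop}\label{ineq}
Let $\pi$ be an irreducible admissible $G$-representation with $\Ord\pi=0$, and suppose $M=\pi^\vee$ has dimension $d\geq1$. Put
\[h_0(n)=\dim_kM/F_0^nM,\qquad h(n)=\dim_kM/(F_0^nM+F_1^nM).\]
Then $\limsup_n n^{-d}\big((q+1)h(n)-2h_0(n)\big)>0$.
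\end{prop}
\begin{pr}
Assume the contrary. We will show that $\pi$ is a quotient of an induced representation.

\emph{Step 1.} Let $\cB$ be the set of standard monomials for the order by $w_1$ and then $w_0$. For $\al\in\cB$ let $\omega(\al)$ be the maximum of $\ord_0$ on the elements with leading monomial $\al$. Then
\begin{equation}\label{super}
w_0(\al)\leq\omega(\al)\leq Pw_1(\al),\qquad \omega(\al+\beta)\geq\omega(\al)+w_0(\beta)\quad\text{if }\al+\beta\in\cB.
\end{equation}
Elements attaining these maxima form a topological basis adapted to both $F_0$ and $F_1$. So the multiset of pairs $(\omega(\al),w_1(\al))$ depends only on the two filtrations. It is symmetric, because $\Pi$ exchanges them. Put $\cB^+=\{\al\in\cB:\omega(\al)<w_1(\al)\}$ and
\begin{gather*}
a(n)=\#\{\al\in\cB^+:w_1(\al)<n\},\qquad c(n)=\#\{\al\in\cB^+:\omega(\al)<n\},\\
a_0(n)=\#\{\al\in\cB:\omega(\al)=w_1(\al)<n\}.
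\end{gather*}
Then $h=2a+a_0$ and $h_0=a+c+a_0$. Our assumption reads
\begin{equation}\label{delta}
2\big((q-1)a-(c-a)\big)+(q-1)a_0\leq o(n^d).
\end{equation}
Note that $c-a$ counts the $\al$ with $\omega(\al)<n\leq w_1(\al)$.

Call a subset of $\cB$ \emph{negligible} if it has $o(n^d)$ elements with $w_1<n$. Call a $d$-dimensional cone $\gamma+\N^\sigma$ \emph{positive} if $\sigma$ contains all upper indices and no lower index.

\emph{Step 2.} We claim that $a_0$ and $qa-c$ are $o(n^d)$, and that for every $\ep>0$:

\smallskip
$(\dagger)$ \emph{Outside a negligible set, each $\al\in\cB^+$ lies in a positive cone and satisfies $\omega(\al)\leq(1+\ep)w_0(\al)$.}
\smallskip

Consider a cone with $|\sigma|=d$ and let $s$ be the number of upper indices in $\sigma$. If $s=0$, then $\omega\geq w_1-O(1)$ on the cone, so it contributes $O(n^{d-1})$ to $c-a$.

Let $s\geq1$. We count the points $\al=\gamma+\lfloor z\rfloor$ by Lebesgue measure on $z\in\mathbb{R}_{\geq0}^\sigma$. Fix the non-upper coordinates of $z$, of total $w_1$-weight $y$, and the direction of its upper part. This leaves a ray, parametrized by the $w_1$-weight $x$ of the upper part, with measure proportional to $d(x^s)$. The rays with $y>n$ contribute $O(n^{d-1})$, and those with $y\leq n$ form a set of measure $O(n^{d-s})$. Let $\kappa$ be $P-1$ times the $w_1$-weight of the lower part of $z$, and put $g(x)=\kappa+\omega(\al)-w_0(\al)$. By (\ref{super}) the function $g$ is nondecreasing and $g\geq\kappa\geq0$. Moreover
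\[w_1(\al)=x+y+O(1),\qquad\omega(\al)=x/P+y+g(x)+O(1).\]
Put $x_1=n-y$. Let $x_2\leq Px_1$ be the larger of $x_1$ and $\sup\{x:x/P+g(x)<x_1\}$, and define $x_0\in[0,x_1]$ by $x_2-x_0=P(x_1-x_0)$.

Up to $O(1)$, the points of the ray counted by $c-a$ lie in $[x_1,x_2]$. If $x_2>x_1$, then for $x<x_2$ we have
\begin{equation}\label{gbound}
g(x)\leq x_1-x_2/P=(1-1/P)x_0,
\end{equation}
whence $w_1(\al)-\omega(\al)\geq(1-1/P)(x-x_0)-O(1)$. So, up to $O(1)$, all of $[x_0,x_1]$ is counted by $a$. The ray therefore contributes to $(q-1)a-(c-a)$ at least $S-O(n^{s-1})$, where
\[S=q(x_1^s-x_0^s)-(x_2^s-x_0^s)=s\int_{x_0}^{x_1}\Big(qx^{s-1}-P\big(Px-(P-1)x_0\big)^{s-1}\Big)dx.\]
Since $q=P^f$ and $s\leq f$, we have $S\geq0$. Since $f\geq2$, equality holds only if $x_0=x_1$, or if $s=f$ and $x_0=0$.

All terms in (\ref{delta}) are thus nonnegative up to $O(n^{d-1})$, so each is $o(n^d)$. This applies to $a_0$, to $qa-c$, to the integral of $S$ over the rays, and to the number of points counted by $a$ outside the intervals $[x_0,x_1]$, including those in cones with $s=0$.

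The function $S$ is continuous and homogeneous in $(x_0,x_1)$. Given $\ep'>0$, it follows that outside a proportion $o(1)$ of the rays either $x_1-x_0\leq\ep'n$, or $s=f$ and $x_0\leq\ep'n$. The intervals of the first kind contain $O(\ep')n^d$ points. On the remaining ones $\kappa$ and $\omega-w_0$ are at most $\ep'n$ by (\ref{gbound}). If $\sigma$ contains a lower index, the condition $\kappa\leq\ep'n$ leaves $O(\ep')n^d$ points. Letting $\ep'\rightarrow0$ proves $(\dagger)$.

\emph{Step 3.} We claim that $\omega\leq(1+\ep)w_0$ holds outside a negligible subset of all of $\cB$.

Exchange the roles of $w_0$ and $w_1$, and of upper and lower indices. This gives $\cB'$, $\omega'$ and $\cB'^+=\{\beta\in\cB':\omega'(\beta)<w_0(\beta)\}$, satisfying the analogue of $(\dagger)$. Let $\mathcal{S}$ be the family consisting of the monomials $\al\in\cB^+$ with $w_1(\al)<Pn$ and the monomials $\beta\in\cB'^+$ with $\omega'(\beta)<Pn$.

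This family is linearly independent in $M/F_1^{Pn}M$. Indeed, let $u$ be a nonzero combination of the $\beta$'s, with $\cB'$-leading monomial $\beta$. Then $\ord_1(u)\leq\omega'(\beta)<\min(Pn,\ord_0(u))$. So the $\cB$-leading monomial of $u$ has $w_1<Pn$ and lies outside $\cB^+$, and it cannot cancel against a combination of the $\al$'s. The span of $\mathcal{S}$ has codimension $h_0(Pn)-a(Pn)-c(Pn)=a_0(Pn)=o(n^d)$.

For $0<\tau<1$ put $w_\tau=(1-\tau)w_0+\tau w_1$ and
\[h_\tau(n)=\dim_kM/F^n_{w_\tau}M,\qquad j_\tau(n)=\#\{\al\in\cB:(1-\tau)\omega(\al)+\tau w_1(\al)<n\}.\]
As $F_1^{Pn}\subseteq F_{w_\tau}^n$, the number $h_\tau(n)$ is at most $o(n^d)$ plus the number of members of $\mathcal{S}$ with $w_\tau<n$. The pairs $(\omega(\al),w_1(\al))$ and $(w_0(\beta),\omega'(\beta))$ are distinct members of the multiset of Step 1. So $(\dagger)$ and its analogue give
\[h_\tau(n)\leq j_\tau((1+\ep)n)+o(n^d)\qquad\text{for all }\ep>0.\]
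Fix $\tau$ so close to $1$ that $\cB$ is also the set of standard monomials for $w_\tau$. Then $h_\tau(n)=\#\{\al\in\cB:w_\tau(\al)<n\}\geq j_\tau(n)$, and we conclude $h_\tau-j_\tau=o(n^d)$. There is an $\ep'>0$ such that this difference counts every $\al$ with $\omega(\al)>(1+\ep)w_0(\al)$ and $n/(1+\ep')\leq w_\tau(\al)<n$. Summing over a geometric progression of $n$ proves the claim.

\emph{Step 4.} If a $d$-dimensional cone has an upper index, then by Step 3 a positive proportion of it lies in $\cB^+$. By $(\dagger)$ it is positive. Conversely, all but a negligible part of a positive cone lies in $\cB^+$. Put $e=e_0(M)=e_1(M)$. Since $h_0=(q+1)a+o(n^d)$, the positive cones contribute $e/(q+1)$ to $e_1(M)$. Step 3 also shows that (\ref{touch}) is an equality for $w'=w_0$, as it is for $w'=w_1$.

Choose an integral weight $w$ for which the leading exponents of the finitely many relations defining $\cB$ are strictly minimal. The components of $\Ch_w(M)$, with multiplicities, are then the coordinate subspaces $\mathbb{A}^\sigma$ of the $d$-dimensional cones. Those of the positive cones meet the others in dimension at most $d-f\leq d-2$. Lem. \ref{split} gives a corresponding decomposition
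\[\tM=\tM^+\oplus\tM^-,\qquad e_1(\tM^+)=e/(q+1).\]
For a subquotient of $\tM$ over a small open subgroup, the right hand side of (\ref{touch}) for the order by $w$ is determined by its characteristic cycle. So both sides are additive, and equality for $w'=w_0,w_1$ passes from $\tM$ to all such subquotients. Hence all subquotients of $\tM^+$ satisfy $e_0=qe_1$, and those of $\tM^-$ satisfy $e_0\leq e_1$.

All subquotients of the summand $\Pi\tM^+$ satisfy $e_1=qe_0$. By purity its projection to $\tM^+$ vanishes. It is therefore a summand of $\tM^-$, with the same multiplicity $e_1=qe/(q+1)$. So $\Pi\tM^+=\tM^-$.

\emph{Step 5.} Let $\iota$ be the projector onto $\tM^-$. By Step 4 it commutes with $I$, and with every endomorphism of $\tM$ that is linear over some open subgroup. Transport by $G$ thus attaches commuting projectors to the oriented edges of the tree, with $\iota$ attached to $(v_0,v_1)$. Opposite edges have complementary projectors.

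The product of the projectors of $(v_0,v_1)$ and $(v_0,v_{-1})$ has an image with $e_1=e_{-1}=qe_0$. Apply (\ref{touch}) to this image with $w=w_0$. A cone with $s$ upper and $u$ lower indices has $\vol_{w_{\pm1}}=P^{\pm(u-s)}\vol_{w_0}$, so every cone would have $u-s=f=s-u$. The image is therefore zero. As $K$ is doubly transitive on the neighbours of $v_0$, the $q+1$ projectors at $v_0$ are orthogonal. Each image has $e_0=e/(q+1)$, so by purity they add up to $1$.

These are the relations among the characteristic functions of the sets of ends beyond the oriented edges. So the locally constant functions on $\mathbb{P}^1(F)$ act $G$-equivariantly on the admissible representation $\tM^\vee$. By \cite{BZ}, 2.23 it is induced from a representation $V'$ of $\bar B$, which is necessarily admissible. The invariants of $V'$ under $\bar B\cap K_l$ and under its conjugates by powers of $t$ are nested and of equal finite dimension. They coincide, so $\bar U$ acts trivially on $V'$. The surjection $\Ind V'=\tM^\vee\rightarrow\pi$ now contradicts $\Ord\pi=0$.
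\end{pr}

\subsection{Counting submodules}

Let $M'$ be the dual of an admissible $G$-representation. For integers $n\geq0$ put
\[M^K_n=\mathfrak{F}^nM',\qquad M_n^N=(\mathfrak{F}^n+\Pi\mathfrak{F}^n\Pi^{-1})M'.\]
These are stable under $K$ and $N$ respectively, and they depend only on the action of $I$. Up to a bounded shift of $n$ they agree with $F_0^nM'$ and $F_0^nM'+F_1^nM'$. Let $\cG$ be $K$ or $N$ and write $M_n=M_n^\cG$. There is an integer $n_1$ with $M_{n+n_1}\subseteq\m M_n\subseteq M_{n+1}$ for all $n$. We say that a $\cG$-submodule $J\subseteq M'$ has \emph{growth} $(d,C_0)$ if
\[\dim_k(J+M_{n-1})/(J+M_n)\leq C_0n^{d-1}\qquad\text{for all }n\geq1.\]

\begin{lem}\label{count}
Fix $d\geq1$, $C_0$, $\varrho$ and $\ep>0$. The set of $\cG$-submodules of $M'$ of rank $\varrho$ and growth $(d,C_0)$ is a countable union of subsets $\mathcal{J}$ with the following property. For all large $n$ and all $\ell$, the number of submodules of codimension $\ell$ of the form $J+M_n$ with $J\in\mathcal{J}$ is at most $|k|^{\varrho\ell+\ep n^d}$.
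\end{lem}
\begin{pr}
Put $\ep'=\ep/3C_0$. Each $J$ satisfies Prop. \ref{rank} for $\ep'$ with some integer $C$. Put $L=\lceil3Cn_1C_0/\ep\rceil+n_1$. As $\m^LJ$ is open in $J$, there is an $n_0$ with $J\cap M_{n_0}\subseteq\m^LJ$. Let $\mathcal{J}$ consist of all $J$ for which given values of $C$ and $n_0$ work.

Let $i\geq n_0$ and fix $S=J+M_i$. We bound the number of possibilities for $J+M_{i+L}$. The submodule
\[S'=(J\cap M_i)+M_{i+L}=(\m^LS+M_{i+L})\cap M_i\]
depends only on $S$, and $(J+M_{i+L})/S'$ is a complement to $W=M_i/S'$ in $S/S'$. The complements form a torsor under $\Hom_\cG(S/M_i,W)\subseteq\Hom_\cG(J,W)$. Here $\dim_kW$ is the increase in codimension from $J+M_i$ to $J+M_{i+L}$. If $i+L\leq n$, then $\dim_kW/\m W\leq n_1C_0n^{d-1}$. So the logarithm to base $|k|$ of the number of possibilities is at most
\[(\varrho+\ep')\dim_kW+Cn_1C_0n^{d-1}.\]
Start from the $i\in[n_0,n_0+L)$ congruent to $n$ modulo $L$, where there are $O(1)$ choices, and take at most $n/L$ steps. In a finite rooted tree, at most $X$ leaves have the property that the product of the branching numbers along their path is at most $X$. Since $\ell\leq C_0n^d$, the logarithm of the number in question is at most $\varrho\ell+2\ep n^d/3+O(1)$.
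\end{pr}

\begin{prop}\label{irr}
Let $Z$ be admissible. Suppose that for every envelope $\Om$ of $Z$ the quotient $\Om/Z$ contains no character and has $\Ord(\Om/Z)=0$. Then there is an envelope for which $\Om/Z$ is irreducible or zero.
\end{prop}
\begin{pr}
Fix one envelope $\Om$ and put $M=\Om^\vee\supseteq M'=(\Om/Z)^\vee$. Let $\mathcal{E}=\Hom_I(M,\m M')$. Then $\mathcal{A}=1+\mathcal{E}$ is a compact group of $I$-automorphisms of $M$, to which we give Haar measure of mass one. For $\gamma\in\mathcal{A}$ keep the action of $K$ on $M$ and conjugate that of $N$ by $\gamma$. This defines an action of $K*_IN$ which preserves $M'$ and does not change $M/M'$. So it defines an envelope $\Om_\gamma$ of $Z$. We show that almost every $\gamma$ has the desired property.

Suppose $\Om_\gamma/Z$ has a proper nonzero subrepresentation. By admissibility it has a proper irreducible one, say $(M'/J)^\vee$ with $J\neq0$. For the original action, $J$ is a $K$-submodule and $J^\flat=\gamma^{-1}J$ is an $N$-submodule of $M'$. As $M$ is torsion free, $\varrho=\rk_KJ$ is positive, and
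\[\rk_IJ=(q+1)\varrho,\qquad\rk_NJ^\flat=(q+1)\varrho/2.\]
Irreducible finite dimensional representations of $G$ are characters, so $M'/J$ has dimension $d\geq1$. Both $J$ and $J^\flat$ have growth $(d,C_0)$ for some integer $C_0$. Let $\ell$ and $\ell^\flat$ be the codimensions of $J+M_n^K$ and $J^\flat+M_n^N$ in $M'$. By Prop. \ref{ineq} there is a rational $c>0$ such that
\begin{equation}\label{excess}
(q+1)\ell^\flat-2\ell\geq cn^d
\end{equation}
for infinitely many integers $n$. Put $\ep=\varrho c/12$. Now fix $d,C_0,\varrho,c$, classes $\mathcal{J}\ni J$ and $\mathcal{J}^\flat\ni J^\flat$ as in Lem. \ref{count}, and an integer constant in Prop. \ref{rank} for the $I$-module $M/J$ and $\ep/3C_0$. There are countably many such data. It suffices to show that the $\gamma$ belonging to one set of data lie in a null set.

Fix a large $n$ and a pair $(J+M_n^K,J^\flat+M^N_n)$ satisfying (\ref{excess}). The first entry determines $\bar J=J+M_n^N$. The $\gamma$ with $\gamma(J^\flat+M_n^N)=\bar J$ form at most one coset of the stabilizer of $\bar J$ in $\mathcal{A}$. This stabilizer is $1+\{u\in\mathcal{E}:uJ\subseteq\bar J\}$. Its index is therefore the order of the image of $\mathcal{E}$ in $\Hom_I(J,W)$, where $W=\m(M'/\bar J)$. We have $\dim_kW=\ell^\flat-O(1)$ and $\dim_kW/\m W=O(1)$. Since $M$ is projective, $\mathcal{E}$ maps onto $\Hom_I(M,W)$. By Prop. \ref{rank} the image in $\Hom_I(J,W)$ has dimension
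\[\dim_k\Hom_I(M,W)-\dim_k\Hom_I(M/J,W)\geq(q+1)\varrho\ell^\flat-\ep n^d.\]
Combine this with Lem. \ref{count} for $K$ and for $N$. For given $\ell$ and $\ell^\flat$, the logarithm to base $|k|$ of the total measure of these cosets is at most
\[\varrho\ell+\frac{q+1}{2}\varrho\ell^\flat-(q+1)\varrho\ell^\flat+3\ep n^d\leq-\frac{\varrho c}{4}n^d.\]
There are $O(n^{2d})$ values of $(\ell,\ell^\flat)$, so the measures are summable over $n$. The Borel--Cantelli lemma finishes the proof.
\end{pr}

\subsection{The cosyzygy}

Let $V$ be as in Thm. \ref{main}. Put $X=\Ind V$ and $j=f-r+1\leq f-1$. Starting from $Z_0=X$, choose successively an envelope $\Om^i$ of $Z_i$ and put $Z_{i+1}=\Om^i/Z_i$. With $\pi=Z_j$ we get an exact sequence
\begin{equation}\label{res}
0\longrightarrow X\longrightarrow\Om^0\longrightarrow\cdots\longrightarrow\Om^{j-1}\longrightarrow\pi\longrightarrow0.
\end{equation}

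\begin{lem}\label{vanish}
For any choice of the envelopes:

(i) $\Ord\pi=0$, and $\pi$ contains no character.

(ii) $\Ext^l_G(\Om^i,X)=0$ for $l\leq j+1$, and $\Ext^2_G(\Om^i,Z_i)=0$.
\end{lem}
\begin{pr}
(i) For $i<j$ we have $H^1\Ord Z_i=H^{i+1}\Ord X=0$. By Lem. \ref{ord}(i) the $\Ord\Om^i$ are therefore the first $j$ terms of a minimal injective resolution of $V$ over $T_0$, with cokernel $\Ord\pi$. This cokernel vanishes by (a).

Let $\eta$ be a character of $G$, so $\eta(t)=\pm1$. The group $\bar U\simeq F$ has no higher cohomology with trivial coefficients, since restriction from a lattice to $p$ times it is zero in positive degrees. Hence $\Ext^l_G(\eta,X)=\Ext^l_{\bar B}(\eta,V)=\Ext^l_T(\eta,V)$, and this vanishes by (b). Now apply Lem. \ref{ord}(ii) repeatedly.

(ii) Counting $K_l$-invariants shows that $X^\vee$ has dimension $f+r$. Its grade is thus $2f-r$, which is at least $j+2$ because $f\geq3$. The dual of $\Om^i$ is projective over $\cG=K,I,N$, so $\Ext^l_\cG(\Om^i,X)=0$ for $l\leq j+1$. The first claim follows from (\ref{MV}). Dimension shifting gives $\Ext^2_G(\Om^i,Z_i)=\Ext_G^{i+2}(\Om^i,X)=0$.
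\end{pr}

By (i) and Prop. \ref{irr} we can choose the last envelope $\Om^{j-1}$ so that $\pi$ is irreducible or zero. By (ii) the group $\Ext_G^j(\pi,X)$ is free of rank one over $\End_G(X)=\End_T(V)$, on the class of (\ref{res}). So $\pi\neq0$. The finite field $\End_G(\pi)$ acts on this free module, hence maps to $k$ by (c), and so equals $k$. Thus $\pi$ is absolutely irreducible. It is not a character and $\Ord\pi=0$, so it is supersingular by the classification of Barthel and Livn\'e \cite{BL}.

Let $D$ be the functor of lifts of the sequence (\ref{res}). Applying Lem. \ref{smooth}(i) from left to right shows that $D\rightarrow D_X$ is formally smooth. Applying Lem. \ref{smooth}(ii) from right to left shows that $D\rightarrow D_\pi$ is formally smooth, and in particular surjective.

We claim that the first morphism factors through the second. Consider two lifts of (\ref{res}) to $A$ with the same last term $\pi_A$ and with first terms $X_A$ and $X_A'$. For a lift $\Om^i_A$ we have $\Ext^l_{A[G]}(\Om_A^i,X)=\Ext^l_G(\Om^i,X)$. By d\'evissage $\Ext^l_{A[G]}(\Om^i_A,X_A')=0$ for $l\leq j$. The first sequence therefore induces a bijection
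\[\Hom_{A[G]}(X_A,X_A')\longrightarrow\Ext^j_{A[G]}(\pi_A,X'_A).\]
Let $u$ correspond to the class of the second sequence. Its reduction fixes the class of (\ref{res}), so it is the identity of $X$. Thus $u$ is an isomorphism of lifts, which proves the claim.

We obtain a morphism $D_\pi\rightarrow D_X$. It is formally smooth because $D\rightarrow D_X$ is, and $D\rightarrow D_\pi$ is surjective. Finally, for $F\neq\Q_p$ and any admissible $V$, induction is an isomorphism $D_V\simeq D_X$ (\cite{HSS}, Thm. 1.1(1) and the remarks following it). The choice of $\pi$ did not involve $\ol$, and the comparison of functors applies equally to (\ref{res}) tensored with a finite extension of $k$. Thm. \ref{main} is proved.

\section{Murphy's law}

Write $T=t^\Z\times\mu'\times\mu\times\Z_p^f$, where $\mu$ is the group of $p$-power roots of unity in $F$ and $\mu'$ has order prime to $p$. Let $S$ be a Cohen--Macaulay quotient of $k[[x_0,\dots,x_f]]$ of dimension $r\geq2$ which is finite over $k[[x_1,\dots,x_f]]$, and let $z\in k^\times\setminus\{\pm1\}$. We let $T$ act on the group ring $S[\mu]$ as follows: $t$ acts by $z(1+x_0)$, the basis of $\Z_p^f$ by $1+x_1,\dots,1+x_f$, the group $\mu$ by multiplication and $\mu'$ trivially.

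The dual $V(S,z)$ satisfies the conditions of Thm. \ref{main}. A lift of a cyclic module is cyclic, and its automorphisms lift. Hence $D_{V(S,z)}(A)$ is the set of $A$-flat quotients of $A[[x_0,\dots,x_f]][\mu]$ which lift $S[\mu]$.

We use the following result of Jelisiejew (\cite{Jel}, Thm. 1.3). \emph{For every pointed scheme $(\mathcal{X},x)$ of finite type over $\Z$ there are smooth morphisms of pointed schemes $(\mathcal{X},x)\leftarrow(\mathcal{Z},\zeta)\rightarrow(\mathcal{Y},y)$ such that $\mathcal{Y}$ is a retract of an open subscheme of the Hilbert scheme of points of $\mathbb{A}^{16}_\Z$.}

\begin{theo}\label{murphy}
Let $f\geq17$. Let $\mathcal{X}$ be a scheme of finite type over $\Z$ and $x\in\mathcal{X}(k)$. After a finite extension of $k$ there is an absolutely irreducible admissible supersingular $G$-representation $\pi$ over $k$ with the following property. If $R$ is the completed local ring of $\mathcal{X}\otimes\ol$ at $x$, there are continuous local $\ol$-algebra homomorphisms
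\[R\longrightarrow R(G,\ol,\pi)\longrightarrow R\]
whose composite is the identity. This holds for every $\ol$ and persists under finite extensions of $k$.
\end{theo}
\begin{pr}
Apply Jelisiejew's theorem to the closed point underlying $x$. Replace $\zeta$ by a closed specialization and $y$ by its image. The section of the retraction takes $y$ to a finite subscheme $\xi$ of $\mathbb{A}^{16}$. Enlarge $k$ so that $\zeta$ is a $k$-point over $x$ and the points of $\xi$ are rational. Let $R'$ be the completed local ring at $\xi$ of the Hilbert scheme over $\ol$. The completed local ring of $\mathcal{Z}\otimes\ol$ is a power series ring over $R$ and also over that of $\mathcal{Y}\otimes\ol$. So $R$ is a retract of $R'[[u_1,\dots,u_a]]$ for some $a$.

Let $S_1,\dots,S_l$ be the local rings of $\xi$, viewed after translation as quotients of $k[[x_0,\dots,x_{15}]]$, and let $S_0=k$. Enlarging $k$ again, choose distinct $z_0,\dots,z_l\in k^\times\setminus\{\pm1\}$ and put
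\[V_\nu=V(S_\nu[[x_{16},\dots,x_f]],z_\nu),\qquad V=V_0\oplus\dots\oplus V_l.\]
Then $V$ satisfies the conditions of Thm. \ref{main} with $r=f-15$. Let $\pi$ be the resulting representation. Since the $z_\nu$ are distinct, $D_V=\prod D_{V_\nu}$.

An element of $D_{V_\nu}(A)$ is finite free over $A[[x_{16},\dots,x_f]][\mu]$. Sending $x_{16},\dots,x_f$ to $0$ and $\mu$ to $1$ therefore defines a morphism $\prod_{\nu\geq1}D_{V_\nu}\rightarrow\Spf R'$. The constant families give a section. An element of $D_{V_0}(A)$ is given by the images of $x_0,\dots,x_{15}$, which are arbitrary elements of $\m_A[[x_{16},\dots,x_f]][\mu]$. Reading off $a$ coefficients retracts $D_{V_0}$ onto $\Spf\ol[[u_1,\dots,u_a]]$.

Altogether we have a morphism $D_V\rightarrow\Spf R$ with a section. By formal smoothness the section lifts to $D_\pi$, successively modulo the powers of the maximal ideal of $R$. So $\Spf R$ is a retract of $D_\pi$.
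\end{pr}

Remark: The map $R\rightarrow R(G,\ol,\pi)$ is injective, so every minimal prime of $R$ is contracted from a minimal prime of $R(G,\ol,\pi)$. For one fixed $F$ these rings can therefore be nonreduced, and there is no finite bound on their number of irreducible components.

\bigskip

If $F$ is allowed to vary, the retraction can be removed.

\begin{theo}\label{exact}
Let $f\geq3$, $\mu=1$ and $|k|>3$. Let $S$ be a complete local Cohen--Macaulay $k$-algebra with residue field $k$, of dimension $\geq2$ and embedding dimension $\leq f$. Then there is an absolutely irreducible admissible supersingular $\pi$ such that $D_\pi$ is formally smooth over the deformation functor of the algebra $S$.
\end{theo}
\begin{pr}
Write $S$ as a quotient of $k[[x_1,\dots,x_f]]$ and send $x_0$ to $0$. Then $D_{V(S,z)}$ is the functor of embedded deformations of $S$. It is formally smooth over the functor of abstract deformations, since one only has to lift the images of the $x_i$. Apply Thm. \ref{main}.
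\end{pr}

By \cite{Vak}, Thm. 1.1, every singularity type of finite type over $\Z$ appears on the versal deformation space of an isolated normal Cohen--Macaulay threefold singularity. Hence, for $(\mathcal{X},x)$ as above, all $F$ of sufficiently large degree with $\mu=1$ have a supersingular $\pi$, over a finite extension of $k$, for which $D_\pi$ and $\Spf R$ are connected by formally smooth morphisms.

\section{Applications to $p$-adic Banach space representations}

Let $\rho$ be a representation over $k$ and let $E$ be a finite extension of $W(k)[1/p]$, with ring of integers $\ol_E$ and residue field $k_E$. A \emph{unitary lift} of $\rho$ over $E$ is a unitary $E$-Banach space representation having an invariant open bounded $\ol_E$-lattice with reduction $\rho\otimes_kk_E$. For absolutely irreducible admissible $\rho$, such a lift exists if and only if the deformation ring of $\rho\otimes_kk_E$ has an $\ol_E$-valued point (\cite{Sch}, Thm. 6.2).

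\begin{theo}\label{banach}
Let $f\geq17$ and $n\geq2$, and let $(\mathcal{X},x)$ be as in Thm. \ref{murphy}. After a finite extension of $k$ there is an absolutely irreducible admissible representation $\rho$ of ${\rm GL}_n(F)$ over $k$, supersingular if $n=2$, such that:

(i) For an artinian local $W(k)$-algebra $A$ with finite residue field $k'$, the representation $\rho\otimes_kk'$ lifts to $A$ if and only if $x$ lifts to $\mathcal{X}(A)$.

(ii) The representation $\rho$ has a unitary lift over $E$ if and only if $x$ lifts to $\mathcal{X}(\ol_E)$.
\end{theo}
\begin{pr}
It suffices to have morphisms in both directions between $D_\rho$ and $\Spf R$, for all $\ol$ and all finite extensions of $k$. Thm. \ref{murphy} provides them for $\pi$ as a representation of $G$.

Consider a lift $\pi_A$ of $\pi$ as a representation of ${\rm GL}_2(F)$. Its endomorphisms are scalars (\cite{Sch}, Lem. 4.2), so it has a central character $\psi$ with values in $1+\m_A$. As $p$ is odd, $\psi$ has a unique square root with values in this group. Twisting by $\psi^{-1/2}\circ\det$ gives a lift as a $G$-representation, naturally in $A$. This settles $n=2$.

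For $n>2$ choose distinct unramified characters $\chi_3,\dots,\chi_n$ of $F^\times$, and let $\rho$ be parabolically induced from $\sigma=\pi\otimes\chi_3\otimes\dots\otimes\chi_n$. It is absolutely irreducible by \cite{Her}, Thm. 1.1, and $D_\rho\simeq D_\sigma$ by \cite{HSS}, Thm. 1.1. Restriction to ${\rm GL}_2(F)$ and tensoring with the Teichm\"uller lifts of the $\chi_i$ give morphisms in both directions between $D_\sigma$ and $D_\pi$.
\end{pr}

\begin{cor}
Let $f\geq17$ and $a\geq1$. For a suitable finite field $k$ there is an absolutely irreducible admissible supersingular representation of ${\rm GL}_2(F)$ over $k$ which lifts to $W(k)/p^a$ but to no $A$ in which $p^a\neq0$. It has no unitary lift over any finite extension $E$.
\end{cor}
\begin{pr}
Take $\mathcal{X}={\rm Spec}\,\Z/p^a$.
\end{pr}

Example: Taking $\mathcal{X}={\rm Spec}\,\Z[u]/(u^a-p)$ gives a supersingular representation which has a unitary lift over $E$ precisely when $E$ contains an $a$-th root of $p$.

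\end{document}
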